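\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\la}{\lambda}
\newcommand{\uz}{\underline{z}}
\newcommand{\Ld}{{}^L}
\newcommand{\vac}{|0\rangle}
\newcommand{\cov}{\langle0|}
\DeclareMathOperator{\Mi}{Mi}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Conn}{Conn}
\DeclareMathOperator{\Hom}{Hom}
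\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Gaudin Bethe Ansatz for arbitrary highest weights and twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gaudin algebra of a simple Lie algebra on a tensor product of Verma modules, with arbitrary complex highest weights, and finite-dimensional irreducible modules. The marked points are arbitrary, and so is the twist $\mu\in\h^*$. We prove that the joint eigenvalues are the Miura transforms of an explicit set of rational connections. In every nonresonant weight the joint eigenspaces of singular vectors are lines, and we determine the annihilator. All these eigenvectors come from Wakimoto modules, even when Bethe roots collide, and this completeness statement holds for all factors from category $\mathcal O$. For finite-dimensional modules we obtain an oper description of the spectrum for every semisimple twist, which was left open by Rybnikov.
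\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gaudin model.}
Let $\g=\n_-\oplus\h\oplus\n_+$ be a complex simple Lie algebra with an invariant form $(\ ,\ )$ and an orthonormal basis $\{x_a\}$. Fix distinct complex numbers $\uz=(z_1,\dots,z_N)$, the \emph{marked points}, and a \emph{twist} $\mu\in\h^*\subset\g^*$. The Gaudin Hamiltonians
\[
\sum_{j\ne k}\sum_a\frac{x_a^{(k)}x_a^{(j)}}{z_k-z_j}+\sum_a\mu(x_a)x_a^{(k)},\qquad k=1,\dots,N,
\]
belong to a commutative algebra $\A_\mu(\uz)\subset U(\g)^{\otimes N}$, the \emph{Gaudin algebra} \cite{FFRe,FFT,R06}. It acts on any tensor product $M=M_1\otimes\dots\otimes M_N$ of $\g$-modules and commutes with the stabilizer $\fl\subset\g$ of $\mu$. Put $\fl_\pm=\fl\cap\n_\pm$. The eigenproblem is posed on the spaces
\[
H_\nu=\{v\in M[\nu]\mid \fl_+v=0\},\qquad \nu\in\h^*.
\]
These are the spaces of singular vectors if $\mu=0$, and the weight spaces if $\mu$ is regular.

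\subsection{Bethe Ansatz and opers.}
A joint eigenvalue of $\A_\mu(\uz)$ is an oper for the Langlands dual Lie algebra. For finite-dimensional irreducible $M_k$, the opers that occur were found by Feigin, Frenkel and Rybnikov \cite{FFRy} when $\mu$ is regular, and by Rybnikov \cite{R} when $\mu=0$. In both cases the space of singular vectors is cyclic and its annihilator is generated by the no-monodromy conditions. Type $A$ had been settled by Mukhin, Tarasov and Varchenko \cite{MTV09}. Lu \cite{Lu} deduced that the eigenspaces are lines in these two cases. Cyclicity holds for all semisimple $\mu$ \cite{R,HKRW}, but an oper description in that generality is left open in \cite{R}.

Less is known for infinite-dimensional modules. Verma modules and their duals are treated in rank one in \cite{MTV08,EFK}, and unitarizable highest weight modules over $\mathfrak{gl}_m$ in \cite{CCL}. The trigonometric model, which has one Verma factor, is shown in \cite{IKR} to have a cyclic vector for generic parameters. A form of the Bethe Ansatz conjecture covering this model is proposed in \cite{EFK}.

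The theorems of \cite{FFRy,R} do not construct eigenvectors. The classical Bethe vectors require distinct Bethe roots, and there can be too few of them even for generic $\uz$ \cite{MV}. Feigin, Frenkel and Reshetikhin \cite{FFRe} obtained these vectors from Wakimoto modules, and Frenkel \cite{F04} proposed to use the same construction when the roots collide.

\subsection{Admissible connections.}\label{sec-adm}
Suppose that each $M_k$ is either a Verma module $M(\la_k)$, with any $\la_k\in\h^*$, or a finite-dimensional irreducible module $V(\la_k)$. In the first case we call $z_k$ a \emph{Verma point}. Given a monic polynomial $Q_i$ for each simple root $\alpha_i$, put
\begin{equation}\label{eq-u}
u(t)=\mu+\sum_k\frac{\la_k}{t-z_k}-\sum_i\alpha_i\frac{Q_i'(t)}{Q_i(t)}.
\end{equation}
The zeros of the $Q_i$ are the \emph{Bethe roots}, and the \emph{weight} of $u$ is $\sum\la_k-\sum(\deg Q_i)\alpha_i$. The connection $u$ has a Miura transform $\Mi(u)$, which is an oper. We call $u$ \emph{admissible} if the following conditions hold.
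\begin{itemize}
\item[(A1)] At each Verma point $z_k$, the residue of $u$ is the highest weight of a Verma submodule of $M(\la_k)$.
\item[(A2)] At each other marked point $z_k$, the oper $\Mi(u)$ has a regular singularity with the residue prescribed by $\la_k$ and has no monodromy. It is regular at all unmarked points of $\C$.
\end{itemize}
Condition (A1) is the strong linkage condition of \cite{BGG}. If the Bethe roots are distinct and unmarked, admissibility is equivalent to the usual Bethe equations.

Let $\rho_\fl$ be half the sum of the positive roots of $\fl$. We call $\nu$ \emph{nonresonant} if
\[
\langle\nu+\rho_\fl,\check\alpha\rangle\notin\{-1,-2,\dots\}\quad\text{for all positive roots $\alpha$ of $\fl$}.
\]
This is no restriction if $\mu$ is regular. If $M$ is finite-dimensional, it holds whenever $H_\nu\neq0$.

\subsection{Results.}
There is no genericity assumption on $\uz$, on $\mu\in\h^*$ or on the highest weights in the following statement.

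\medskip
\noindent{\bf Main Theorem.} {\em Let each $M_k$ be a Verma module or a finite-dimensional irreducible module. The joint eigenvalues of $\A_\mu(\uz)$ on $M$ are exactly the opers $\Mi(u)$ with $u$ admissible. If $\nu$ is nonresonant, then $H_\nu^*$ is cyclic, and the joint eigenvectors in $H_\nu$, up to scalars, are in bijection with the admissible connections of weight $\nu$. If all $M_k$ are finite-dimensional, then $H_\nu$ is cyclic, and its spectrum is the scheme of monodromy-free opers of formal type $(\mu,\nu)$ at infinity.}
\medskip

For $\mu=0$ the last assertion is the theorem of \cite{R}, taken weight by weight. The full statement, Theorem~\ref{thm-main}, also describes the annihilator in the presence of Verma factors. It rests on Theorem~\ref{thm-complete}: for arbitrary factors from category $\mathcal O$, the construction of \cite{FFRe} gives \emph{all} eigenvectors of nonresonant weight. We call the vectors given by this construction \emph{generalized Bethe vectors}.

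\medskip
\noindent{\bf Main Corollary.} {\em Let all $M_k$ be finite-dimensional and irreducible. For real $\uz$ and $\mu$, the generalized Bethe vectors form a basis of $M^{\fl_+}$. For an arbitrary twist in $\g^*$, the joint eigenvalues on $M$ are the same as for its semisimple part.}
\medskip

The proof has three steps. First, we identify $H_\nu^*$ with the coinvariants of a Wakimoto module placed at infinity. Second, we factor each eigenspace into a tensor product of local spaces, one for each point of $\C$. This is an elementary analogue of the compatibility of localization with constant terms in the geometric Langlands theory. Third, we bound the local spaces by taking leading terms, which are governed by the open orbit of a Borel subgroup in its nilradical. The only earlier completeness result that we use is the one-point theorem of \cite{FFRy} for a principal nilpotent twist.

Cyclicity can fail for resonant $\nu$, and also if Verma modules are replaced by their contragredients. Two things are not achieved here. For reducible Verma factors the annihilator is described as a flat limit rather than by equations. For non-semisimple twists we find only the set of eigenvalues.

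\subsection{The paper is organized as follows.}
Section~\ref{sect-prelim} sets up Gaudin algebras, opers and Wakimoto modules. The theorems are stated and proved in Section~\ref{sect-results}. Section~\ref{sect-sharp} contains the two counterexamples just mentioned.

\section{Preliminaries}\label{sect-prelim}

\subsection{Notation.}
We write $\fb_\pm=\h+\n_\pm$, $Q_+$ for the semigroup spanned by the simple roots, $\hgt$ for the height, and $f=\sum f_i\in\n_-$ for the principal nilpotent element. We put $x_n=x\otimes t^n$, $\g_-=t^{-1}\g[t^{-1}]$ and $\partial^{(n)}=\partial_t^n/n!$. All rings $R$ are commutative $\C$-algebras.

The $M_k$ always belong to category $\mathcal O$, and $M^\vee$ is the contragredient of $M$. The current algebra $\g[t]$ acts on $M^\vee$ by $x_n\mapsto\sum_kz_k^nx^{(k)}$. For $z=z_k$ we write $M_z=M_k$ and $\la_z=\la_k$. For an unmarked point $z$ we put $M_z=V(0)$ and $\la_z=0$.

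\subsection{Gaudin algebras.}
Let $\fz\subset U(\g_-)$ be the center of the affine vertex algebra at the critical level. For $\mu\in\g^*$ and a monomial $S=x^1_{-n_1-1}\cdots x^r_{-n_r-1}$ put
\[
S^\mu(t)=\partial^{(n_r)}x^r(t)\cdots\partial^{(n_1)}x^1(t),\quad\text{where}\quad x(t)=\mu(x)+\sum_{n\ge0}x_nt^{-n-1},
\]
and extend by linearity. After evaluation at $\uz$, the coefficients of the $S^\mu(t)$ with $S\in\fz$ generate $\A_\mu(\uz)$. Our order of factors is opposite to that of \cite{R}. This gives the same algebra, because $\fz$ is the centralizer of the quadratic Segal--Sugawara vector \cite{R08} and is therefore stable under the antipode.

For $\mu\in\h^*$ these operators are fixed by the Chevalley anti-involution \cite{Lu}. Hence $H_\nu^*=(M^\vee/\fl_-M^\vee)[\nu]$ as $\A_\mu(\uz)$-modules.

The recursion for normally ordered products gives the following rule for a vector $w$ of a right module over the affine algebra $\widehat\g$:
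\begin{equation}\label{eq-field}
wx_n=\mu(x)\delta_{n,-1}w\ \text{ for all }n<0\quad\Longrightarrow\quad w\,Y(S,t)=w\,S^\mu(t).
\end{equation}

Let $\A_f\subset U(\g)$ be the algebra with $N=1$, $z_1=0$ and twist $(f,\cdot)$. For $S\in\fz$ homogeneous of conformal weight $r$, write $S^f(t)=\sum_{n\ge0}S^f_nt^{n-r}$. The element $S_n^f$ lowers the height of weights by $n$, and $S^f_0$ is central.

\begin{Theorem}[{\cite[Corollary 2 and its proof]{FFRy}}]\label{thm-ffr}
The module $V(\la)$ is generated over $\A_f$ by its highest weight vector $v_\la$.
\end{Theorem}

\subsection{Opers.}\label{sec-opers}
Let $\Ld\g=\Ld\n_-\oplus\h^*\oplus\Ld\n_+$ be the Langlands dual algebra, with Chevalley generators $\check e_i,\check f_i$, and put $p_{-1}=\sum\check f_i$. We take the group $\Ld G$ simply connected. An oper over a differential algebra $(A,D)$ is an $\Ld N_+(A)$-orbit of operators $D+p_{-1}+v$ with $v\in\Ld\fb_+\otimes A$. The action is free, and each orbit has a canonical representative $D+p_{-1}+\sum v_jp_j$, functorially in $A$ \cite{DS}. The Miura transform $\Mi(u)$ of $u\in\h^*\otimes A$ is the orbit of $\nabla_u=D+p_{-1}-u$.

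The Feigin--Frenkel isomorphism \cite{F07} provides generators $S_j\in\fz$ corresponding to the $v_j$. The \emph{Gaudin oper} is the oper with operator coefficients $v_j=S_j^\mu(t)$. Its coefficients generate $\A_\mu(\uz)$, so a joint eigenvalue is an oper.

For dominant integral $\la$, let $\Op^\la$ be the scheme of opers on the punctured disc having a representative $t^{\la}\nabla t^{-\la}$ with
\begin{equation}\label{eq-lareg}
\nabla=\partial+\sum_it^{\langle\la,\check\alpha_i\rangle}\check f_i+v(t),\qquad v\in\Ld\fb_+[[t]].
\end{equation}
This is the scheme defined by the residue and no-monodromy conditions, and $\Op^0$ consists of the regular opers. The center acts on the Weyl module induced from $V(\la)$ through $\C[\Op^\la]$ \cite{FG}. Consequently, if $M_z=V(\la_z)$, the expansion of the Gaudin oper at $z$ lies in $\Op^{\la_z}$ \cite{F04,FFT}. This deduction is local and does not involve $\mu$ or the other factors.

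Let $\mathbf E_i$ be the irreducible $\Ld G$-module with lowest weight $-\check\omega_i$ and lowest vector $\mathbf e_i$. Let $D_i(g)$ be the coefficient of $\mathbf e_i$ in $g\mathbf e_i$. The next lemma is the description of Miura opers by flags from \cite{F04}, in the form that we need.

\begin{Lemma}\label{lem-flag}
Let $R$ be local Artinian, and let $\nabla$ be of the form \eqref{eq-lareg} over $R$. The connections $u\in\h^*\otimes R((t))$ whose Miura transform is the oper of $\nabla$ are exactly
\begin{equation}\label{eq-flag}
u=\frac{\la}{t}-\sum_i\alpha_i\frac{q_i'}{q_i},\qquad q_i=D_i(\Gamma),
\end{equation}
where $\Gamma\in\Ld G(R[[t]])$ solves $\nabla\Gamma=0$ and all $q_i$ are invertible in $R((t))$.
\end{Lemma}

\begin{proof}
The condition on $u$ says that $t^{-\la}\nabla_ut^\la=n^{-1}\nabla n$ for some $n\in\Ld N_+(R((t)))$. Then the flag $n\,\Ld B_-$ is horizontal for $\nabla$, so $\Gamma=nb$ for some solution $\Gamma$ and some $b\in\Ld B_-(R((t)))$. The Cartan part $h$ of $b$ satisfies $h'h^{-1}=u-\la/t$, and $D_i(\Gamma)=h^{-\check\omega_i}$. This gives \eqref{eq-flag}. Conversely, if the $q_i$ are invertible, then $\Gamma$ has a Gauss decomposition $nb$, and the argument can be reversed.
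\end{proof}

Let $\Conn_{\mu,\nu}$ be the scheme of series
\[
u=\mu+\nu t^{-1}+\sum_{n\ge1}u_nt^{-n-1},\qquad u_n\in\h^*.
\]
An oper has \emph{type $(\mu,\nu)$} if its expansion at infinity is the Miura transform of such a series.

\begin{Lemma}\label{lem-mono}
Let $u\in\Conn_{\mu,\nu}(R)$ and $\tilde u\in\Conn_{\mu,\tilde\nu}(R)$ have the same Miura transform, where $R\ne0$. Then $\nu+\rho_\fl$ and $\tilde\nu+\rho_\fl$ are conjugate under the Weyl group of $\fl$. If $\nu=\tilde\nu$ is nonresonant, then $u=\tilde u$.
\end{Lemma}

\begin{proof}
Suppose that $\langle\mu,\check\alpha_i\rangle\ne0$. The equation $y'=y^2+\langle u,\check\alpha_i\rangle y$ has a unique solution $y\in R[[t^{-1}]]$ with constant term $-\langle\mu,\check\alpha_i\rangle$. The gauge transformation $\exp(y\check e_i)$ takes $u$ to $u+y\alpha_i=s_i(u)+O(t^{-2})$. This is a bijection $\Conn_{\mu,\nu}\to\Conn_{s_i\mu,s_i\nu}$ commuting with $\Mi$. It preserves nonresonance, since $s_i$ keeps the positive roots of $\fl$ positive. After finitely many such steps $\fl$ becomes a standard Levi subalgebra. So we assume that it is standard, and then $\rho$ may replace $\rho_\fl$.

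We use the following consequence of the functoriality of canonical forms, for $D=\partial$ and $D=t\partial$. If two operators $D+p_{-1}+v$ have coefficients in $R[[t^{-1}]]$ and agree modulo $t^{-1}$, then any gauge transformation in $\Ld N_+(R((t^{-1})))$ between them is $1$ modulo $t^{-1}$.

Let $g^{-1}\nabla_ug=\nabla_{\tilde u}$, so that $g\equiv1$. Put $\mathfrak p=\Ld\fl+\Ld\fb_-$. Write $g=e^Yg_1$, where $Y$ lies in the nilradical opposite to $\mathfrak p$ and $g_1$ lies in the Levi subgroup. The connection $e^{-Y}\nabla_ue^Y$ is $\mathfrak p$-valued. Hence the leading coefficient of $Y$ is killed by $\ad(p_{-1}-\mu)$ acting on $\Ld\g/\mathfrak p$. This operator is invertible, so $Y=0$.

Now project to $\Ld\fl$, discard the central term $\mu$, multiply by $t$ and conjugate by $t^\rho$. The connection $\nabla_u$ becomes
\[
t\partial+p_{-1}^\fl-\nu-\rho+O(t^{-1}),
\]
and similarly for $\tilde u$. Comparing canonical forms modulo $t^{-1}$ proves the first assertion.

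If $\nu=\tilde\nu$, then $t^\rho gt^{-\rho}\equiv1$. The leading term $Xt^{-m}$, $m\ge1$, of its logarithm satisfies
\[
[p^\fl_{-1}-\nu-\rho,X]\equiv mX\pmod{\Ld\fb_-}.
\]
The eigenvalues of the operator on the left are the numbers $-\langle\nu+\rho,\check\alpha\rangle$ with $\alpha$ a positive root of $\fl$. None of them equals $m$, so $g=1$.
\end{proof}

\subsection{Wakimoto modules.}
Let $F=\C[a_{\alpha,n}]_{n<0}\otimes\C[a^*_{\alpha,n}]_{n\le0}$, with $\alpha$ running over the positive roots, be the vacuum module of the Weyl algebra with relations $[a_{\alpha,n},a^*_{\beta,m}]=\delta_{\alpha\beta}\delta_{n,-m}$. It is a vertex algebra generated by the fields $a_\alpha(t)=\sum a_{\alpha,n}t^{-n-1}$ and $a_\alpha^*(t)=\sum a^*_{\alpha,n}t^{-n}$. We use three gradings:
\begin{itemize}
\item the \emph{energy}, equal to $-n$ on a mode with index $n$;
\item the \emph{weight}, equal to $\alpha$ on $a_\alpha$ and $-\alpha$ on $a_\alpha^*$;
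\item the \emph{degree}, equal to $1$ on $a_\alpha$ and $-1$ on $a_\alpha^*$.
\end{itemize}
Put $\PP=\C[a_{\alpha,n}]_{n<0}$, and let $\pi:F\to\PP$ set all $a^*$ equal to zero.

Take exponential coordinates $y_\alpha$ on the open cell $N_+\subset G/B_-$. Let $x\in\g$ act by the vector field $\sum P^x_\alpha\,\partial/\partial y_\alpha$, with coordinates scaled so that $e_\alpha$ equals $\partial/\partial y_\alpha$ at the origin. Let $r^x(g)$ be the Cartan component of $\Ad(g^{-1})x$. For $u=\sum u_nt^{-n-1}\in\h^*((t))$, the Wakimoto module $F_u$ is the space $F$ with the critical level action
\begin{equation}\label{eq-wak}
\sum_nx_nt^{-n-1}=\sum_\alpha{:}P^x_\alpha(a^*)a_\alpha{:}+\sum_\alpha C^x_\alpha(a^*)\,\partial a^*_\alpha+\langle u(t),r^x(a^*)\rangle .
\end{equation}
Here the $C^x_\alpha$ are certain polynomials. All terms have the weight of $x$, so $C^x_\alpha=0$ for $x\in\fb_+$. We need three known facts; see \cite{F07} for the first two and \cite{FFRe,F04} for the third.
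\begin{itemize}
\item[(W1)] The field $Y(S_j,t)$ acts on $F_u$ by the coefficient $v_j(t)$ of $\Mi(u)$.
\item[(W2)] If $u=\chi/t+O(1)$, the energy zero part $\C[a^*_{\alpha,0}]$ is a $\g[[t]]$-submodule isomorphic to $M(\chi)^\vee$.
\item[(W3)] If $u=-\alpha_i/t+c+O(t)$, then $\Mi(u)$ is regular if and only if $\langle c,\check\alpha_i\rangle=0$. In that case $F_u$ has a nonzero $\g[[t]]$-invariant vector.
\end{itemize}

By \eqref{eq-wak}, $x_n$ raises the degree by at most $1$. Its part of degree $1$ is $a_{x,n}$, where $a_x$ depends linearly on $x\in\g/\fb_-$ and $a_{e_\alpha}=a_\alpha$. For $x\in\fb_-$, denote by $\tilde x_n$ the part of degree $0$. It is quadratic up to the scalar $u_n(x)$, and
\begin{equation}\label{eq-lead}
[\tilde x_n,a_{y,m}]=a_{[x,y],n+m}.
\end{equation}
For $n\ge0$, it preserves $\PP$ and multiplies $\vac$ by $u_n(x)$.

\subsection{Coinvariants and Bethe vectors.}
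The graded dual of $F$ is the right module $F'=\C[a_{\alpha,n}]_{n\ge0}\otimes\C[a^*_{\alpha,n}]_{n>0}$ generated by $\cov$. Its full dual $\widehat F$ is a completion of $F$, and we define $\widehat\PP$ likewise. For $u\in\h^*\otimes R((t^{-1}))$, formula \eqref{eq-wak} defines a right action of $\widehat\g$ on $F'_u=F'\otimes R$. Property (W1) persists, since each matrix coefficient involves only finitely many $u_n$. Put
\[
\CC_u=F'_u\otimes_{U(\g[t])}M^\vee .
\]
This $R$-module is compatible with base change. For $R=\C$ we have $\CC_u^*=\Hom_{\g[t]}(M^\vee,\widehat F_u)$.

For a finite set $Z=\{s_1,\dots,s_m\}\subset\C$ containing the marked points, the correlation functions of the vertex algebra $F$ define a map
\[
\iota:F^{\otimes Z}\to\widehat F,\qquad A_1\otimes\dots\otimes A_m\mapsto Y(A_1,s_1)\cdots Y(A_m,s_m)\vac .
\]
By Wick's theorem, $\iota$ is the product of the expansions of its arguments, up to contractions of an $a$ with an $a^*$. Hence it is injective and preserves weight and degree.

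Let $u$ be rational with finite poles in $Z$, and let $u_z$ be its expansion at $z$. The rationality of correlation functions \cite{FB} and the residue theorem show that $\iota:\bigotimes_zF_{u_z}\to\widehat F_u$ commutes with $\g[t]$. Define the \emph{local spaces}
\[
\LL_z(u)=\Hom_{\g[[t-z]]}(M_z^\vee,F_{u_z}),
\]
where $M_z^\vee$ is an evaluation module. If $z$ is unmarked and $u$ is regular there, then $\LL_z(u)=\C\vac$. Given $\phi_z\in\LL_z(u)$, the functional $\cov\circ\iota\circ\bigotimes\phi_z$ on $M^\vee$ is a vector of $M$. This is the \emph{generalized Bethe vector}. For distinct unmarked Bethe roots it is the classical one \cite{FFRe}.

\section{Main results}\label{sect-results}

\subsection{Formulation of the Main Theorem}
We begin with the statement that holds throughout category $\mathcal O$.

\begin{Theorem}\label{thm-complete}
Let $M_1,\dots,M_N\in\mathcal O$ and $\mu\in\h^*$, and let $\nu$ be nonresonant. Every joint eigenvalue of $\A_\mu(\uz)$ on $H_\nu$ is $\Mi(u)$ for a unique $u\in\Conn_{\mu,\nu}$. This $u$ is rational with simple poles. For every such rational $u$, the generalized Bethe vectors define an isomorphism of $\bigotimes_{z\in\C}\LL_z(u)$ onto the joint eigenspace with eigenvalue $\Mi(u)$.
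\end{Theorem}

Now let the $M_k$ be as in \S\ref{sec-adm}, and let $\sum\la_k-\nu=\sum\beta_i\alpha_i\in Q_+$. Let $\ZZ_\nu$ be the scheme of collections of monic polynomials $Q_i$ of degrees $\beta_i$ satisfying three conditions:
\begin{itemize}
\item the values of the $Q_i$ at the Verma points are invertible;
\item for $u$ given by \eqref{eq-u}, the coefficients of $\Mi(u)$ have no unmarked poles in $\C$;
\item $\Mi(u)$ lies in $\Op^{\la_k}$ at each marked point that is not a Verma point.
\end{itemize}

\begin{Theorem}\label{thm-main}
Let each $M_k$ be a Verma module or a finite-dimensional irreducible module, and let $\mu\in\h^*$. In \textup{(b)--(d)}, assume that $\nu$ is nonresonant.
\begin{enumerate}
\item[(a)] The joint eigenvalues of $\A_\mu(\uz)$ on $M$ are the opers $\Mi(u)$ with $u$ admissible.
\item[(b)] The module $H_\nu^*$ is cyclic. The joint eigenspaces in $H_\nu$ are lines spanned by generalized Bethe vectors, one for each admissible $u$ of weight $\nu$.
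\item[(c)] If the Verma factors are irreducible, the image of $\A_\mu(\uz)$ in $\End H_\nu$ is $\C[\ZZ_\nu]$. In general, the spectrum of this image is the flat limit of such schemes, as the highest weights of the Verma factors approach their values along a generic line with the $\beta_i$ fixed.
\item[(d)] If all $M_k$ are finite-dimensional, then $H_\nu$ and $M^{\fl_+}$ are cyclic. Moreover, $\Mi$ identifies $\ZZ_\nu$ with the scheme of opers of type $(\mu,\nu)$ that lie in $\Op^{\la_z}$ at every $z\in\C$.
\end{enumerate}
\end{Theorem}

\begin{proof}[Proof of the Main Corollary]
For real parameters, $\A_\mu(\uz)$ is generated by Hermitian operators \cite[Lemma 2]{FFRy}, so the first assertion follows from (b). Any twist is conjugate to an element $\mu+\eta$ of $\fb_+\subset\g\cong\g^*$, where $\mu\in\h$ is conjugate to its semisimple part and $\eta\in\n_+$. The difference $S^{\mu+\eta}(t)-S^\mu(t)$ strictly raises weights. Hence the two families have the same joint eigenvalues.
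\end{proof}

\subsection{The point at infinity.}
Let $\B=\C[\Conn_{\mu,\nu}]$, and let $\mathbf u$ be the tautological connection over $\B$.

\begin{Proposition}\label{prop-inf}
For nonresonant $\nu$, the map $m\mapsto\cov\otimes m$ induces an isomorphism $H_\nu^*\cong\CC_{\mathbf u}$. It takes the Gaudin oper to $\Mi(\mathbf u)$. The algebras $\A_\mu(\uz)$ and $\B$ have the same image in $\End H_\nu^*$.
\end{Proposition}

For $\mu=0$ this rests on the known isomorphism between Verma and Wakimoto modules \cite{F07}, and we borrow from there the use of the Kac--Kazhdan theorem. Wakimoto modules with irregular singularities appear in \cite{FFT}, and an isomorphism theorem for them under a regularity condition appears in \cite{Irr}.

\begin{proof}
\emph{Step 1: a filtration.} Let $\fm$ be the sum of the root spaces not in $\fl$. Put $\epsilon=0$ on $\fl$ and its roots, and $\epsilon=\frac12$ on $\fm$ and its roots. Grade $F'_{\mathbf u}$ by \emph{order}, assigning to $u_n$, $a_{\alpha,n}$ and $a^*_{\alpha,n}$ the orders $n$, $n+\epsilon(\alpha)$ and $n-\epsilon(\alpha)$. Orders in $F'_{\mathbf u}$ are nonnegative, and the pieces of fixed order and weight are finite-dimensional. We claim that for $x$ in $\fl$ or in $\fm$,
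\begin{equation}\label{eq-order}
x_n-\mu(x)\delta_{n,-1}\ \text{ raises the order by at most }\ n+\epsilon(x).
\end{equation}

Let $I$ be the ideal of $\exp\fl_+\subset N_+$. It is generated by the $y_\alpha$ with $\epsilon(\alpha)=\frac12$. The terms of \eqref{eq-wak} not involving $\mu$ contain at most one $a$, so they raise the order by at most $n+\frac12$. For $x\in\fl$ the vector field of $x$ is tangent to $\exp\fl_+$, which improves this bound to $n$. The term involving $\mu$ is the mode of index $n+1$ of the function $g\mapsto\mu(\Ad(g^{-1})x)$. After subtracting $\mu(x)$, this function lies in $I$, and it lies in $I^2$ if $x\in\fl$. This proves \eqref{eq-order}. Denote by $\bar x_n$ the part of order exactly $n+\epsilon(x)$ of the operator in \eqref{eq-order}.

It follows that $\cov$ satisfies the hypothesis of \eqref{eq-field} and is killed by $\fl_-$. Also, $\h$ acts on it by $\nu$. We obtain a map of right $\g[t]$-modules
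\begin{equation}\label{eq-iso}
\C_\nu\otimes_{U(\h+\fl_-)}U(\g[t])\longrightarrow F'_{\mathbf u}.
\end{equation}
Filter the source by assigning order $n+\epsilon(x)$ to $x_n$. Its PBW generators then have the same orders and weights as the generators of $F'_{\mathbf u}$. Indeed, $e_{\alpha,n}$ matches $a_{\alpha,n}$, the Cartan modes match the $u_n$, and $f_{\alpha,n}$ matches $a^*_{\alpha,n+2\epsilon(\alpha)}$. So \eqref{eq-iso} is an isomorphism if it is surjective on filtered pieces. By induction on the order and then on the height, it suffices to prove that
\begin{equation}\label{eq-span}
F'_{\mathbf u}=\C\cov+\sum F'_{\mathbf u}\,\bar x_n,\qquad x_n\in\fl_++\fm+t\g[t].
\end{equation}

\emph{Step 2: proof of \eqref{eq-span}.} Suppose that it fails. Then the graded dual $\mathcal D$ of $F'_{\mathbf u}$ contains a homogeneous $\xi\ne0$ which vanishes on $\cov$ and is killed by all these $\bar x_n$. For $h\in\h$ and $n\ge1$, the operator $\bar h_n$ is $u_n(h)$ plus an operator on $F'$. The operator $\bar e_{\alpha,n}$ is $a_{\alpha,n}$ plus terms of lower degree. By induction, $\xi$ is therefore determined by its values on $\C[a^*_{\alpha,n}]_{n>0}$. So $\h$ acts on $\xi$ by $\nu+\gamma$ with $0\ne\gamma\in Q_+$.

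Taking leading terms in the relations of $\widehat\g$ gives
\[
[\bar x_n,\bar y_m]=\mu([x,y])\,\delta_{n+m,-1},\qquad x,y\in\fm .
\]
It also shows that the $\bar x_n$ with $x\in\fl$ form an affine algebra of level $-\frac12\tr_\g$, which acts on this Heisenberg algebra by the adjoint action. Here $\tr_\g$ denotes the trace form of a representation.

The form $\mu([\ ,\ ])$ is nondegenerate on $\fm$, and the modes with $n\ge0$ act locally nilpotently on $\mathcal D$. Hence $\mathcal D$ is the tensor product of the Fock module with the joint kernel $\mathcal K$ of these modes. The quadratic currents $J^x$, $x\in\fl$, of the Heisenberg algebra have level $-\frac12\tr_\fm$, and $J^x_n\mathcal K=0$ for $n\geq0$. Thus the operators $\bar x_n-J^x_n$ make $\mathcal K$ a module over $\widehat\fl$ of level $-\frac12\tr_\fl$, which is the critical level. The vector $\xi\in\mathcal K$ is singular.

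Dividing the character of $\mathcal D$ by that of the Fock module, we see that $\mathcal K$ has the character of the Verma module over $\widehat\fl$ with highest weight $\nu$. Apply the Kac--Kazhdan theorem \cite{KK} to each simple ideal of $\fl$. At the critical level it shows that $\nu+\gamma+\rho_\fl$ is obtained from $\nu+\rho_\fl$ by reflections in integral roots of $\fl$. Since $\nu$ is nonresonant, this forces $-\gamma\in Q_+$, a contradiction.

\emph{Step 3.} Tensoring \eqref{eq-iso} with $M^\vee$ gives $H^*_\nu\cong\CC_{\mathbf u}$. By \eqref{eq-field} and (W1), the Gaudin oper acts as $\Mi(\mathbf u)$. So the image of $\A_\mu(\uz)$ is contained in that of $\B$. By Lemma~\ref{lem-mono}, this inclusion is an epimorphism of finite-dimensional commutative algebras. Such an epimorphism is surjective.
\end{proof}

\subsection{Factorization.}
The action of $\n_+[t]$ on $F$ does not depend on $u$.

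\begin{Lemma}\label{lem-symbol}
For any $\n_+[t]$-module $K$, the map $\phi\mapsto\pi\phi$ is a bijection
\[
\Hom_{\n_+[t]}(K,\widehat F)\longrightarrow\Hom_\C(K,\widehat\PP).
\]
If the values of $\pi\phi$ have degree at most $p$, then so do those of $\phi$, and the components of degree $p$ of $\phi$ and $\pi\phi$ coincide.
\end{Lemma}

\begin{proof}
Grade $F'$ dually to $F$, so that the degree of a monomial is the number of $a^*$ minus the number of $a$. Let $w$ be a monomial in the $a^*$. Let $X$ be an ordered monomial of length $|X|$ in the $e_{\alpha,n}$, $n\ge0$. Then $wX$ is the corresponding monomial of $F'$, of degree $\deg w-|X|$, plus terms of higher degree. The pieces of fixed energy and weight are finite-dimensional. So the vectors $wX$ form a basis of $F'$, and those with $\deg w-|X|\ge q$ span the part of degree at least $q$. Both assertions now follow from the identity
\begin{equation}\label{eq-pair}
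\langle wX,\phi(m)\rangle=\langle w,\pi\phi(Xm)\rangle .\qedhere
\end{equation}
\end{proof}

Let $E_\nu\subset\Hom_{\n_+[t]}(M^\vee,\widehat F)$ consist of the maps taking weight $\nu+\gamma$ to weight $\gamma$ for all $\gamma$. Let $\h[t]$ act on it by $h_n\cdot\phi=\phi h_n-h_n^0\phi$, where $h^0_n$ is given by \eqref{eq-wak} with $u=0$. If $u_0=\nu$, then $\CC_u^*\subset E_\nu$, and $h_n$ acts on this subspace by $u_n(h)$.

Define $E_{z,\chi}$ in the same way, using $M_z^\vee$, the coordinate $t-z$ and the uncompleted space $F$. Put $E_z=\bigoplus_\chi E_{z,\chi}$. By Lemma~\ref{lem-symbol},
\begin{equation}\label{eq-E}
E_\nu\cong\bigoplus_{\gamma\in Q_+}M[\nu+\gamma]\otimes\widehat\PP[\gamma],\qquad
E_{z,\chi}\cong\bigoplus_{\gamma\in Q_+}M_z[\chi+\gamma]\otimes\PP[\gamma],
\end{equation}
and both sums are finite. Every element of $E_z$ has bounded energy. The algebra $(t-z)\h[t]$ lowers the energy, so $\h[t]$ acts on $E_{z,\chi}$ locally finitely, with generalized eigenvalue $h_n\mapsto\chi(h)z^n$. Composition with $\iota$ is an injective $\h[t]$-equivariant map $\bigotimes_{z\in Z}E_z\to\bigoplus_\nu E_\nu$.

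\begin{Proposition}\label{prop-fact}
Let $M_k\in\mathcal O$, and let $\nu\in\h^*$ be arbitrary.
\begin{enumerate}
\item If $u\in\h^*\otimes R((t^{-1}))$ and $u_0=\nu$, then $\CC_u$ is finitely generated over $R$.
\item Every $\h[t]$-finite vector of $E_\nu$ lies in $\iota(\bigotimes_{z\in Z}E_z)$ for some finite $Z$.
\item Let $u\in\h^*((t^{-1}))$. Then $\CC_u=0$ unless $u$ is rational and all its poles in $\C$ are simple. For such $u$, the map $\iota$ gives $\bigotimes_z\LL_z(u)\cong\CC_u^*$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Filter $E_\nu$ by degree. This filtration is finite and $\h[t]$-stable. By Lemma~\ref{lem-symbol}, its $p$th quotient is the degree $p$ part of \eqref{eq-E}, with the natural action of $\h[t]$.

Identify $a_{\alpha,-k-1}$ with the functional on $\C[t]$ that extracts the coefficient of $t^k$. Then the $p$th quotient is dual to a direct summand of a finite sum of copies of $\C[t_1,\dots,t_p]$. On each copy $h_n$ acts, up to an additive scalar, as multiplication by $-\sum_j\gamma_j(h)t_j^n$ for some positive roots $\gamma_j$. The polynomials
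\[
\sum_j\hgt(\gamma_j)\,t_j^n,\qquad 1\le n\le p,
\]
have no common zero other than the origin. This follows from the Vandermonde determinant and the positivity of the heights. Hence $\C[t_1,\dots,t_p]$ is a finite module over $S(\h[t])$.

It follows that the predual $\mathcal E_\nu\subset F'\otimes_{U(\n_+[t])}M^\vee$ of $E_\nu$ is finitely generated over $S(\h[t])$. Since $\CC_u$ is a quotient of $\mathcal E_\nu\otimes_{S(\h[t])}R$, this proves (1).

It also follows that an $\h[t]$-finite functional on $\C[t_1,\dots,t_p]$ vanishes on an ideal of finite codimension. Such a functional is a sum of products of functionals $q\mapsto\partial^{(k)}q(z)$. The latter is the image under $\iota$ of the element $a_{\alpha,-k-1}$ placed at $z$. So, by \eqref{eq-E}, the top degree component of a finite vector $\phi\in E_\nu$ is also the top component of some $\phi'\in\iota(\bigotimes E_z)$. The difference $\phi-\phi'$ is finite and has smaller degree. Induction proves (2).

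For (3), let $0\ne\phi\in\CC_u^*$. By (2), $\phi=\iota(\xi)$. Comparing eigenvalues of $\h[t]$, we find weights $\chi_z$ with $\xi\in\bigotimes E_{z,\chi_z}$ and $u_n=\sum_z\chi_zz^n$ for $n\ge0$. Thus $u$ is a polynomial plus $\sum\chi_z/(t-z)$. Now $\iota$ is injective and commutes with $\g[t]$, so $\xi$ is $\g[t]$-invariant. On maps of bounded energy, $\g[t]$ acts through its quotient $\prod_z\g[t]/(t-z)^K$ for some $K$. Hence $\xi$ is invariant under each factor, that is, $\xi\in\bigotimes\LL_z(u)$. The opposite inclusion follows from the equivariance of $\iota$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-complete}]
By Proposition~\ref{prop-inf}, the joint eigenspaces in $H_\nu$ are the nonzero spaces $\CC_u^*$ with $u\in\Conn_{\mu,\nu}$, embedded by $\phi\mapsto\cov\circ\phi$. The eigenvalue is $\Mi(u)$, and it determines $u$ by Lemma~\ref{lem-mono}. Apply Proposition~\ref{prop-fact}(3).
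\end{proof}

\subsection{The local spaces.}
In the next two propositions $u=\chi/t+O(1)\in\h^*((t))$. We will use one observation in both proofs. The regular part of $u$ contributes only terms that lower the energy further. So the top energy component of a $\g[[t]]$-map from an evaluation module to $F_u$ is a $\g[[t]]$-map to $F_{\chi/t}$.

\begin{Proposition}\label{prop-verma}
For every $\la\in\h^*$,
\[
\Hom_{\g[[t]]}(M(\la)^\vee,F_u)=\Hom_\g(M(\chi),M(\la)).
\]
In particular, by \cite{BGG}, this space has dimension at most one.
\end{Proposition}

\begin{proof}
By (W2), it suffices to show that every map $\phi$ in the left-hand side has energy zero. We may assume that $u=\chi/t$ and that $\phi\ne0$ has pure energy.

Identify $M(\la)^\vee$ with the energy zero part $F_0$ of $F_{\la/t}$, so that it too is graded by degree. The map $\pi\phi$ has finite rank and is supported on finitely many weights. Hence there is a constant $C$ such that \eqref{eq-pair} vanishes unless $\deg w\le C$ and $\deg m+|X|\ge-C$. So $\phi$ raises the degree by at most $2C$. Let $\sigma\neq0$ be the component that raises it the most.

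This component intertwines the leading terms of the two actions. In particular it commutes with the $a_{\alpha,0}$, and its image is killed by the $a_{\alpha,n}$ with $n>0$. Therefore $\sigma$ is a polynomial in the $a_{\alpha,n}$, $n\le0$, applied to $F_0\subset F$. View $\sigma$ as a function of $L=\sum_{k\ge0}L_kt^k\in\n_-[[t]]$ by setting $a_{y,-k}=(y,L_k)$.

The image of $\sigma$ is also killed by $\tilde x_n$ for $x\in\fb_-$ and $n\ge1$. By \eqref{eq-lead}, this means that the function $\sigma$ is invariant under the adjoint action of $t\fb_-[[t]]$. If $L_0$ is a regular nilpotent element, then $[\fb_-,L_0]=\n_-$, and hence
\[
[t\fb_-[[t]],L]=t\n_-[[t]].
\]
So $\sigma$ depends only on $L_0$. That is, it has energy zero, and so does $\phi$.
\end{proof}

\begin{Proposition}\label{prop-fd}
Let $\la$ be dominant integral. The space $\Hom_{\g[[t]]}(V(\la),F_u)$ has dimension at most one. It vanishes unless $\la-\chi\in Q_+$ and $\Mi(u)\in\Op^\la$. Its nonzero elements have energy at most $b=\hgt(\la-\chi)$, and it depends only on $u$ modulo $t^b$.
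\end{Proposition}

\begin{proof}
Let $\phi\ne0$ belong to this space. Then $\la-\chi=\sum b_i\alpha_i\in Q_+$ by \eqref{eq-E}. Also $\Mi(u)\in\Op^\la$ by (W1), since $\phi$ extends to the Weyl module.

Let $p$ be the top degree of $\phi$. By Lemma~\ref{lem-symbol}, the top component $\phi_p$ takes values in $\PP$. View $\PP$ as the functions on $\n_-[[t]]$ by setting $a_{y,-k-1}=(y,L_k)$. By \eqref{eq-lead}, $\phi_p$ is a polynomial map $\n_-[[t]]\to V(\la)^*$ that is $\fb_-[[t]]$-equivariant up to a character. Since $[\fb_-[[t]],f]=\n_-[[t]]$, all its derivatives at the constant series $f$ are determined linearly by its value $\ell\in V(\la)^*$ there. Hence $\ell\ne0$.

For $w\in F$ of degree at most $q$, let $\ev_q(w)$ be the value at $f$ of the degree $q$ component of $\pi w$. Let $\psi$ be the character $x_{-n}\mapsto\delta_{n,1}(f,x)$ of $U(\g_-)$. The description of leading terms gives $\ev_{q+1}(x_{-n}w)=\psi(x_{-n})\ev_q(w)$ for $n\ge1$. A monomial $X\in U(\g_-)$ of energy $n$ has length at most $n$, and $\psi(X)=0$ if its length is smaller. Therefore
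\[
\ev_{p+n}(X\phi(v))=\psi(X)\,\ell(v).
\]

Let $S\in\fz$ be homogeneous, and let $S_{[n]}$ be its mode of energy $n\ge1$. In the Weyl module $U(\g_-)\otimes V(\la)$ we have $(\psi\otimes1)(S_{[n]}v)=S^f_nv$, by the recursion that gives \eqref{eq-field}. Hence
\[
\ell(S_n^fv)=\ev_{p+n}(S_{[n]}\phi(v)).
\]
The right side is zero, because $S_{[n]}$ acts on $F_u$ by a scalar and $\phi(v)$ has degree at most $p$. By Theorem~\ref{thm-ffr}, $V(\la)=\C v_\la+\sum_{S,\,n\ge1}S_n^fV(\la)$. We conclude that $\ell(v_\la)\ne0$.

By weights, $\ell(v_\la)$ is a nonzero multiple of the coefficient of $\prod_ia_{\alpha_i,-1}^{b_i}$ in $\phi(v_\la)$. So this coefficient is an injective linear functional on our space, which proves the dimension bound. Applied to the top energy component of $\phi$, the same fact shows that the top energy is $b$. Finally, a term $ct^j$ of $u$ with $j\ge b$ does not affect the action of $\g[[t]]$ on vectors of energy at most $b$.
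\end{proof}

\subsection{Existence.}
From now on the $M_k$ are as in \S\ref{sec-adm}. We allow a polynomial twist in the next statement. This leaves enough room to separate colliding Bethe roots.

\begin{Proposition}\label{prop-exist}
Let $R$ be local Artinian. Let $u$ be given by \eqref{eq-u} with monic $Q_i\in R[t]$ and with $\mu$ replaced by a polynomial $\mu(t)\in\h^*[t]$. Assume that the $Q_i$ are invertible at the Verma points, and that $\Mi(u)\in\Op^{\la_z}(R)$ at every other $z\in\C$. Then $\CC_u\cong R$.
\end{Proposition}

\begin{proof}
Let $z$ be a zero of $\Pi=\prod Q_i$ modulo the maximal ideal of $R$. Near $z$, Lemma~\ref{lem-flag} expresses $u$ through a connection \eqref{eq-lareg} with some $v(t)$ and an initial value $g=\Gamma(z)$. Truncate $v$ to a polynomial of degree less than $K$. For $K$ large, this changes $u$ only by an element of $\h^*\otimes\Pi R[[t-z]]$.

Let $T$ be the product, over all these $z$, of the manifolds of pairs $(v,g)$ with $\deg v<K$ and $g\in\Ld G$. Our data define a point $\tau_0\in T$ and a local homomorphism $\mathcal O_{T,\tau_0}\to R$ from the ring of holomorphic germs.

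For $\tau\in T$, formula \eqref{eq-flag} at $z$ gives entire functions $q_i$ of $t$, and a connection $u_{z,\tau}$ whose Miura transform is regular away from $z$. For $\tau$ near $\tau_0$, let $Q_{i,\tau}$ be the product over $z$ of the Weierstrass polynomials of the $q_i$. Put $\Pi_\tau=\prod Q_{i,\tau}$ and
\[
u_\tau=\mu(t)+r_\tau(t)+\sum_k\frac{\la_k}{t-z_k}-\sum_i\alpha_i\frac{Q_{i,\tau}'}{Q_{i,\tau}} .
\]
Here $r_\tau$ is the unique polynomial of degree less than $\deg\Pi$ such that $u_\tau-u_{z,\tau}$ is holomorphic and divisible by $\Pi_\tau$ near each $z$. It depends holomorphically on $\tau$ by Weierstrass division. Under $\mathcal O_{T,\tau_0}\to R$ we have $r_\tau\mapsto0$ and $u_\tau\mapsto u$.

For a dense set of $\tau$, the zeros of $\Pi_\tau$ are simple and unmarked. To see this, fix $v$ and let $\Gamma_v$ be the solution equal to $1$ at $z$. The map $(t,g)\mapsto\Gamma_v(t)g$ is a submersion, and the divisors $D_i=0$ in $\Ld G$ are reduced, irreducible and distinct. By Sard's theorem, for almost all $g$ the curve $\Gamma_v(t)g$ meets their union transversally at smooth points, and avoids it at marked values of $t$.

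At a simple zero of $\Pi_\tau$, the connections $u_\tau$ and $u_{z,\tau}$ have the same residue and the same constant term. So the local space of $u_\tau$ there is nonzero by (W3). At the marked points it is nonzero by (W2). Thus $\CC_{u_\tau}\ne0$ for a dense set of $\tau$, by Proposition~\ref{prop-fact}(3).

Let $\CC$ be the module of coinvariants of the family $u_\tau$ over the ring of holomorphic functions on a small polydisc around $\tau_0$. It is finitely generated by Proposition~\ref{prop-fact}(1). It is faithful, since a dense set of its fibers is nonzero. Its fiber at $\tau_0$ has dimension at most one, by Propositions~\ref{prop-fact}, \ref{prop-verma} and \ref{prop-fd}. By Nakayama's lemma, its localization at $\tau_0$ is cyclic and faithful, hence free of rank one. Base change to $R$ gives $\CC_u\cong R$.
\end{proof}

\begin{Corollary}\label{cor-adm}
Let $u=\mu+O(t^{-1})\in\h^*[[t^{-1}]]$. Then $\dim\CC_u=1$ if $u$ is admissible, and $\CC_u=0$ otherwise.
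\end{Corollary}

\begin{proof}
By Propositions~\ref{prop-fact}, \ref{prop-verma} and \ref{prop-fd}, it remains to prove the following. If $u=\chi/t+O(1)$ and $\Mi(u)\in\Op^\la$, then $\Hom_{\g[[t]]}(V(\la),F_u)\ne0$.

Truncating the regular part of $u$ at a sufficiently high order changes neither this space nor the condition on $\Mi(u)$. Also $\la-\chi\in Q_+$ by Lemma~\ref{lem-flag}. So Proposition~\ref{prop-exist} applies to the truncated connection, with $N=1$, $z_1=0$, $M_1=V(\la)$ and $R=\C$. Now use Proposition~\ref{prop-fact}(3).
\end{proof}

\subsection{Proof of the Main Theorem.}\

\smallskip
\emph{Part (b).} The description of the eigenspaces follows from Theorem~\ref{thm-complete} and Corollary~\ref{cor-adm}. Dually, every fiber of the module $H_\nu^*$ has dimension at most one. So it is cyclic by Nakayama's lemma.

\smallskip
\emph{Part (c).} Suppose first that the Verma factors are irreducible. By Proposition~\ref{prop-inf}, the image of $\A_\mu(\uz)$ is a finite-dimensional quotient of $\B$. Let $R$ be one of its local factors, and let $u\in\Conn_{\mu,\nu}(R)$ be the corresponding connection.

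The module $H_\nu^*=\CC_{\mathbf u}$ is a quotient of $\mathcal E_\nu$. So the summand of $H_\nu$ belonging to $R$ embeds in $E_\nu$, with $h_n$ acting as $u_n(h)$. By Proposition~\ref{prop-fact}(2), it lies in some $\iota(\bigotimes E_{z,\chi_z})$. Hence $u$ is a rational function with coefficients in $R$, whose polar part at $z$ is given by the action of $\h[t]$ on the factor $E_{z,\chi_z}$.

At a Verma point we have $\chi_z=\la_z$ by irreducibility. Then $E_{z,\chi_z}$ is a line by \eqref{eq-E}, so the polar part is exactly $\la_z/(t-z)$. At every other point $\Mi(u)\in\Op^{\la_z}(R)$, by \S\ref{sec-opers}. Lemma~\ref{lem-flag} and Weierstrass preparation now show that $u$ has the form \eqref{eq-u}. Thus $u\in\ZZ_\nu(R)$.

Conversely, let $u\in\ZZ_\nu(R)$ with $R$ local Artinian. By Proposition~\ref{prop-exist}, $H_\nu^*\otimes_\B R=\CC_u\cong R$. So the homomorphism $\B\to R$ kills the annihilator of $H_\nu^*$. The spectrum and $\ZZ_\nu$ therefore have the same Artinian points. Both are of finite type and the first is finite, so they coincide.

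In the general case, move the weights along a generic line. Near the given point $\nu$ remains nonresonant, and away from that point the Verma factors are irreducible. The Verma module over $\fl$ with a nonresonant highest weight is projective, and its simple quotient occurs in no other Verma module. Hence $\dim H_\nu$ is the coefficient of this module in the expansion of the character of $M$ in Verma characters of $\fl$. This number is constant along the line, so the spaces $H_\nu^*$ form a vector bundle. A cyclic vector at the given point extends to a cyclic section. Therefore the images of $\A_\mu(\uz)$ form a flat family.

\smallskip
\emph{Part (d).} Here $M^\vee\cong M$ and $M=M^{\fl_+}\oplus\fl_-M$, so $H_\nu\cong H^*_\nu$ is cyclic. By Lemma~\ref{lem-mono}, the spaces $H_\nu$ for different $\fl$-dominant $\nu$ have disjoint spectra. So $M^{\fl_+}$ is cyclic as well.

Take an oper over a ring $R$ that lies in $\Op^{\la_z}$ at every $z\in\C$, and equals $\Mi(u)$ at infinity with $u\in\Conn_{\mu,\nu}(R)$. By Lemma~\ref{lem-mono}, it suffices to show that $u$ has the form \eqref{eq-u}. Put
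\[
T_i=\prod_k(t-z_k)^{\langle\la_k,\check\alpha_i\rangle},\qquad \tilde u=u-\sum_k\frac{\la_k}{t-z_k}.
\]
The local gauge transformations into the form \eqref{eq-lareg} can be approximated by one with poles only at the $z_k$, since $\Ld N_+$ is unipotent. We obtain a connection
\[
\nabla=\partial+\sum T_i\check f_i+v,\qquad v\in\Ld\fb_+\otimes R[t],
\]
and an element $n\in\Ld N_+(R((t^{-1})))$ such that $n^{-1}\nabla n=\partial+\sum T_i\check f_i-\tilde u$.

Fix $i$. Rescale the weight spaces of $\mathbf E_i$ by powers of $t$ so as to cancel the growth of the $T_j$, and then apply $n$. This gives an $R[[t^{-1}]]$-lattice $\Lambda\subset\mathbf E_i\otimes R((t^{-1}))$ such that $\nabla$ preserves each $t^m\Lambda$ and acts on $t^m\Lambda/t^{m-1}\Lambda$ by the constant matrix $p_{-1}-\mu$. For $m\ll0$, the lattice $t^m\Lambda$ contains no nonzero polynomial vector. Hence every element of $\mathbf E_i\otimes R[t]$ is killed by a nonzero complex polynomial in $\nabla$.

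Since $[\nabla,t]=1$, Kashiwara's lemma for the Weyl algebra gives
\[
\mathbf E_i\otimes R[t]=\bigoplus_{c\in\C}\ker(\nabla-c)\otimes\C[t],
\]
where only finitely many summands are nonzero. On the summand indexed by $c'$, the operator $\nabla-c$ is $\partial+c'-c$. It follows that every solution of $\nabla y=cy$ in $\mathbf E_i\otimes R((t^{-1}))$ is a polynomial.

Let $Q_i=t^{\beta_i}(1+O(t^{-1}))$ be the series with $Q_i'/Q_i=\langle\mu-\tilde u,\check\omega_i\rangle$. The vector $y=Q_i\,n\mathbf e_i$ satisfies $\nabla y=\langle\mu,\check\omega_i\rangle y$, and its lowest component is $Q_i$. So $Q_i$ is a polynomial, as required.

\smallskip
\emph{Part (a).} Let $u$ be admissible, of any weight. Choose $0\ne\phi\in\CC_u^*$. Let $W\subset F'_u$ be the largest $\widehat\g$-submodule annihilating $\phi(M^\vee)$. It is a proper submodule. Choose a monomial $w\notin W$ of minimal order.

The estimate \eqref{eq-order} remains true when the $u_n$ are specialized to numbers. So $w$ satisfies the hypothesis of \eqref{eq-field} modulo $W$, and $wU(\widehat\g)\subset wU(\g[t])+W$. Hence the functional $m\mapsto\langle w,\phi(m)\rangle$ is a nonzero vector of $M$. By \eqref{eq-field} and (W1), it is a joint eigenvector with eigenvalue $\Mi(u)$.

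Conversely, take a joint eigenvalue on a weight space $M[\nu]$, and choose regular twists $\mu_j\to\mu$. The joint spectrum of commuting matrices varies continuously. So by (b), our eigenvalue is a limit of opers $\Mi(u^j)$, where $u^j$ is admissible for $\mu_j$. Pass to a subsequence along which each Bethe root converges in $\mathbb P^1$. Then $u^j$ converges, locally uniformly away from the limiting poles, to a connection $u$ of the form \eqref{eq-u}. Our eigenvalue is $\Mi(u)$.

Let $\Pi_j$ be the monic polynomial whose zeros are the Bethe roots with finite limits. The contribution of the other roots to $u^j$ tends to zero on compact sets. Replace this contribution by its remainder modulo $\Pi_j$, and call the result $\tilde u^j$. By Propositions~\ref{prop-verma} and \ref{prop-fd}, the local spaces at the zeros of $\Pi_j$ do not change. Those at the remaining points are nonzero by (W2). Hence $\CC_{\tilde u^j}\ne0$.

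The connections $\tilde u^j$ have polynomial parts of bounded degree and a fixed coefficient of $t^{-1}$. Their expansions at infinity converge to that of $u$ coefficientwise. By Proposition~\ref{prop-fact}(1), nonvanishing of the coinvariants is a closed condition on such connections. So $\CC_u\ne0$, and $u$ is admissible by Corollary~\ref{cor-adm}.\qed

\section{Sharpness of the hypotheses}\label{sect-sharp}

\subsection{Resonant weights.}
Let $\g=\mathfrak{sl}_2$, $\mu=0$, $M=M(0)\otimes M(0)$ and $\nu=-\alpha$. Then $\langle\nu+\rho,\check\alpha\rangle=-1$. The two-dimensional space $M[\nu]$ consists of singular vectors, and the Gaudin Hamiltonians and both Casimir elements vanish on it. So $H_\nu$ is a two-dimensional joint eigenspace, and Theorem~\ref{thm-main}(b) fails for this resonant weight.

\subsection{Contragredient Verma modules.}
Replacing Verma factors by their contragredients does not change the composition factors, so it does not change the joint eigenvalues on $M$. It can change the dimensions of the eigenspaces. The following example was suggested by a similar failure of the Gorenstein property for $GL_3$ in \cite{HHS}.

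\begin{Proposition}
Let $\g=\mathfrak{sl}_3$, let $\mu$ be regular, and let $z_1=0,z_2,\dots,z_5$ be distinct. Put
\[
u=-\frac{2\rho}{t}+\frac{\mu\,t^4}{(t-z_2)\cdots(t-z_5)} .
\]
Let $\la_1=0$, and let $\la_k$ be the residue of $u$ at $z_k$ for $k\ge2$. Then $\Mi(u)$ has an eigenspace of dimension at least two in a weight space of $\bigotimes_kM(\la_k)^\vee$. Consequently, the same weight space of $\bigotimes_kM(\la_k)$ is not cyclic, and the image of $\A_\mu(\uz)$ on it is not a Frobenius algebra.
\end{Proposition}

\begin{proof}
We apply Theorem~\ref{thm-complete} with $M_k=M(\la_k)^\vee$. The local spaces at $z_2,\dots,z_5$ are nonzero by (W2). It suffices to find two independent $\g[[t]]$-maps $M(0)\to F_{-2\rho/t}$ of energy at most $4$, since such maps are unaffected by terms $O(t^4)$ of the connection.

The oper $\Mi(-2\rho/t)$ is homogeneous and has the same residue as $\Mi(0)$, so it equals $\Mi(0)$. By the proofs of Corollary~\ref{cor-adm} and Proposition~\ref{prop-fd}, there is a nonzero map of energy $4$ that factors through $V(0)$.

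Next, $\vac$ is a highest weight vector of weight $-2\rho$ and level $-3$. Its value on the affine simple coroot is $-3+4=1$. So $e_{\theta,-1}^2\vac=a_{\theta,-1}^2\vac$, where $\theta$ is the highest root, is a singular vector of weight $0$ and energy $2$. It gives the second map.

Dually, the weight space of $\bigotimes M(\la_k)$ has a fiber of dimension at least two, so it is not cyclic. By Theorem~\ref{thm-main}(b), this space is the coregular representation of the image of $\A_\mu(\uz)$. Hence that image is not Frobenius.
\end{proof}

\end{document}
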